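\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[The holonomy at infinity of a polynomial foliation]{The holonomy at infinity of a polynomial foliation:\\ a generic Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textit{Abstract.} {\footnotesize We prove that a generic polynomial vector field of degree $n\geq 3$ on $\C^2$ is determined, up to affine equivalence, by the formal conjugacy class of the holonomy of the line at infinity. The corresponding result was known in degree two. The proof extends to the whole plane the transverse objects preserved by the holonomy, and computes the variation of the holonomy by periods.}

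\section*{Introduction}

A foliation has two sorts of invariants. Some are read on its equation, like the position of the singular points and the eigenvalues at these points. Others come from its solutions, like the holonomy of an invariant curve. The passage from the equation to the holonomy is transcendental, and one would like to know how much it forgets.

For quasi-homogeneous germs, E. Paul showed in \cite{P} that Galois reducibility can be decided on the holonomy of one projective line of the exceptional divisor. His key remark is that a transverse equation preserved by this holonomy is single-valued along the line. It then crosses the singular points, by a result of G. Casale \cite{Cas}, and becomes global. He also treats the foliation as a perturbation of its initial part, and expresses the holonomy of the reducible models by periods. We use these two ideas at the line at infinity, where a polynomial vector field is a perturbation of its homogeneous part of top degree.

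\bigskip

Let $\mathcal A_n$ be the set of polynomial vector fields $v=P\partial_x+Q\partial_y$ of degree $n$ such that $yP_n-xQ_n$ has $n+1$ distinct linear factors, where $P_n$, $Q_n$ are the terms of degree $n$. The line at infinity $L$ is invariant and carries $n+1$ singular points. Their complement $L^*$ is a leaf. We say that $v$ and $v'$ in $\mathcal A_n$\\
-- are \textit{affinely equivalent} if they differ by an affine change of coordinates and a constant factor;\\
-- have \textit{the same holonomy} if the holonomy representations of their leaves at infinity are formally conjugate, the two fundamental groups being identified by an orientation preserving homeomorphism between these leaves.

The Torelli problem for $\mathcal A_n$ is the following: \textit{is a generic vector field affinely equivalent to every vector field with the same holonomy?}

This question arises from the work of Yu. Ilyashenko \cite{I1}, who used the holonomy at infinity to prove that a generic foliation has no nontrivial topologically trivial deformation; see also \cite{GM,LSS,IY}. He later showed that a generic topological class contains at most countably many affine classes \cite{I2}, and with V. Moldavskis that it contains finitely many when $n=2$ \cite{IM}. These results start from a homeomorphism of the projective plane. The hypothesis of the Torelli problem is much weaker, since it only concerns formal germs along one leaf. It gives no correspondence between the $n^2$ finite singular points. It does not say that the two punctured lines are conformally equivalent, and it determines the indices at infinity only modulo integers. V. Ram\'{\i}rez \cite{R} gave a positive answer for $n=2$ and analytic conjugacies, by an explicit computation of the first Taylor coefficients of the holonomy. To our knowledge no other degree was known. We prove in Theorem \ref{main}:

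\medskip
\textbf{Theorem 1.} \textit{For every $n\geq3$ there is a residual subset of full measure in $\mathcal A_n$ with the following property. If $v$ belongs to this subset, every $v'\in\mathcal A_n$ with the same holonomy as $v$ is affinely equivalent to $v$.}
\medskip

No assumption is made on $v'$. Some assumption on $v$ is necessary: a logarithmic foliation with poles along $n+1$ affine lines has linear holonomy, wherever the lines are. A main step of the proof is a bound on families of this kind, given in Proposition \ref{linear} and Theorem \ref{iso}:

\medskip
\textbf{Theorem 2.} \textit{Fix generic indices at infinity. The holonomy is linear only for the above logarithmic foliations. If a manifold $Y$ of normalized vector fields is fibered by families of dimension $f\geq1$ with constant nonlinear holonomy, then $f\leq n-2$ and $Y$ has codimension at least $f+2$.}
\medskip

Section 1 contains the extension argument, and Section 2 the proof of Theorem 2. In Section 3 we show, by means of periods, that a graded polynomial change of the coefficients which preserves the holonomy is trivial. In Section 4 we deduce from Theorem 2 that any failure of Theorem 1 would produce a nontrivial change of this kind. We end with some open questions.

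\section{The holonomy of a perturbed homogeneous vector field}

From now on $n\geq 3$, and $\mathcal V_n$ is the space of all vector fields of degree at most $n$. For $v\in\mathcal V_n$ we set
$$\omega=P\,dy-Q\,dx,\qquad J=\det Dv,\qquad \nabla s=v(s)-s\dv v .$$
For any vector field $X$ we have
\begin{equation}\label{bott}\nabla(\omega(X))=\omega([v,X]).\end{equation}
A zero of $v$ in $\C^2$ is \textit{traceless} if $\dv v$ vanishes there. The Baum--Bott index of a nondegenerate zero is the value of $(\dv v)^2/J$.

Let $v\in\mathcal A_n$. After a linear change of coordinates and multiplication by a constant, the top degree part of $\omega$ is
$$\omega_n=\Delta\sum_{j=0}^n\lambda_j\frac{dl_j}{l_j},\qquad \Delta=l_0\cdots l_n,\qquad\sum\lambda_j=1,$$
with $l_0=x$ and $l_j=y-a_jx$ for $j\geq1$, where $a_1=0$, $a_2=1$. The $\lambda_j$ are the \textit{indices} at infinity. If none vanishes, $P_n$ and $Q_n$ are coprime. Then $A=\C[x,y]/(P,Q)$ has dimension $n^2$, and an element of $(P,Q)$ of degree $d$ is a combination of $P$ and $Q$ with coefficients of degree at most $d-n$. We let $\lambda$ vary in the connected set
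$$\Lambda=\{\textstyle\sum\lambda_j=1,\ \operatorname{Im}\lambda_1>0,\ \lambda_0\neq1\},$$
which contains almost every system of indices after renumbering.

Let $W\subset\mathcal V_{n-1}$ be defined by the vanishing of the coefficients of $y^{n-1}\partial_x$ and $x^{n-1}\partial_y$. A translation by $(b_1,b_2)$ changes these coefficients by nonzero multiples of $(1-\lambda_0)b_1$ and $(1-\lambda_1)b_2$. So a unique translation puts $v$ in the \textit{normalized} form $v=v_n+w$, $w\in W$. We give the \textit{weight} $k$ to the coefficients of degree $n-k$. The \textit{dilation} $v\mapsto t^nv(\cdot/t)$ multiplies them by $t^k$. A polynomial map is \textit{graded} if it commutes with dilations.

Let $T$ be the Teichm\"uller space of the sphere with $n+1$ punctures. A point $\tau\in T$ gives the $a_j$, and it identifies $\pi_1(L^*)$ with the free group $\pi$ on loops $\gamma_1,\dots,\gamma_n$ around $a_1,\dots,a_n$. For fixed $\lambda$, the normalized vector fields are parametrized by
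$$m=(\tau,w)\in M=T\times W,\qquad N:=\dim M=n^2+2n-4.$$

Put $\mu_j=e^{-2\pi i\lambda_j}$. We call $\lambda$ \textit{generic} if it avoids a subset of measure zero, stable under integer translations, which will be enlarged finitely many times. We always require that no proper partial sum of the $\lambda_j$ is real, that the $\lambda_j$ are distinct modulo $\Z$, and that $\mu_1,\dots,\mu_n$ are algebraically independent over $\Q$. The indices are algebraic functions of $v$. Hence a constructible subset of $\mathcal V_n$ of codimension at least $c$, invariant under affine equivalence, has codimension at least $c$ in $M$ for generic $\lambda$.

\bigskip

Since $|\mu_1|\neq1$, the holonomy along $\gamma_1$ is linearizable, holomorphically in the parameters. We obtain a multivalued first integral near $L^*$,
$$u=u_1+u_2+\cdots,\qquad u_1=\prod l_j^{-\lambda_j},$$
where $u_k$ is homogeneous of degree $-k$, and $u$ is multiplied by $\mu_1$ along $\gamma_1$. Continuation along $\gamma\in\pi$ turns $u$ into $h_\gamma(u)$. We write
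$$h_{\gamma_j}(u)=\mu_ju\Big(1+\sum_{k\geq1}h_{j,k}u^k\Big),\qquad h=(h_{j,k})_{2\leq j\leq n,\ k\geq1}.$$
Each $h_{j,k}$ is holomorphic on $\Lambda\times M$ and has weight $k$, so it is a polynomial in $w$. Define $g$ by $du=g\omega$. It is multiplied by $h_\gamma'(u)$ along $\gamma$, and
\begin{equation}\label{g}\nabla(\varphi/g)=v(\varphi)/g\quad\text{for every function }\varphi.\end{equation}

Suppose that $v$ is given by $(\lambda,m)$ with $\lambda$ generic, and that $v'$ has the same holonomy. We number the singular points of $v'$ at infinity, and mark its leaf at infinity, by means of the given homeomorphism. The multipliers agree, so $\lambda'-\lambda\in\Z^{n+1}$. The formal conjugacy commutes with $u\mapsto\mu_1u$, so it is linear, and a dilation removes it. Thus $v'$ is affinely equivalent to the field given by some $(\lambda',m')$ with
\begin{equation}\label{same}\lambda'-\lambda\in\Z^{n+1},\qquad h(\lambda',m')=h(\lambda,m).\end{equation}

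Here is the form that the extension argument of \cite{P} takes at infinity.

\begin{lem}\label{ext} Let $\lambda$ be generic. Let $s=\sum_{k\leq n+1}s_k$ be a formal series, where $s_k$ is homogeneous of degree $k$, holomorphic and single-valued outside $\Delta=0$. If $\nabla s$ is a polynomial, so is $s$.\end{lem}

\begin{proof} We use descending induction on $k$. If the terms of degree greater than $k$ are polynomials, then $v_n(s_k)-s_k\dv v_n$ is a polynomial. This is a first order linear differential equation for $s_k$ on $L$, with a regular singularity at each point $l_j=0$. The homogeneous equation has the solution $\Delta u_1^{n+1-k}$, whose exponent at $l_j=0$ is $e=1-(n+1-k)\lambda_j$. In a local coordinate $z$, and after division by a unit, $s_k$ therefore becomes a Laurent series $\sigma$ such that $z\sigma'-e\sigma$ is holomorphic. As $e$ is not a negative integer, $\sigma$ is holomorphic. So $s_k$ is holomorphic on $\C^2\setminus\{0\}$. It is a polynomial, and it is zero if $k<0$.\end{proof}

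\begin{prop}\label{linear} Let $\lambda$ be generic. Then $h(m)=0$ if and only if
$$\omega=\Delta_c\sum\lambda_j\frac{dl_j}{l_j+c_j},\qquad\Delta_c=\prod(l_j+c_j),$$
for some constants $c_j$ with $c_0=c_1=0$.\end{prop}

\begin{proof} The condition is clearly sufficient. Conversely, if $h(m)=0$, then $s=-u/g=\Delta+\cdots$ is single-valued, and $\nabla s=0$ by (\ref{g}). So $s$ is a reduced polynomial of degree $n+1$, and $\omega/s$ is closed. Let $\nu_i$ be its residue along the irreducible factor $g_i$ of $s$. The form $\omega/s-\sum\nu_i\,dg_i/g_i$ has polynomial coefficients of negative degree, so it vanishes. Comparing top degree terms, we get $\nu_i=\lambda_j$ whenever $l_j$ divides the top degree part of $g_i$. The $\lambda_j$ are distinct, so each $g_i$ has degree one. Finally, the normalizing translation is the one which makes $c_0=c_1=0$.\end{proof}

Statements of this type are classical, see \cite{CLS}. We denote this element of $W$ by $w(c)$. The locus $h=0$ has dimension $2n-3$ in $M$. Each $c_j$ is a linear function of the weight one part of $w(c)$, because the terms of degree $n$ of $yP-xQ$ are $\sum c_j(1-\lambda_j)\Delta/l_j$.

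The next statement is a quantitative form of the usual argument on unfoldings \cite{I1,GM}.

\begin{prop}\label{inf} Let $\lambda$ be generic. To each $\delta\in\ker dh_m$, with associated variation $\delta v$ of $v$, corresponds a polynomial $s_\delta$ of degree at most $n+1$ such that
\begin{equation}\label{unf}\nabla s_\delta=-\omega(\delta v).\end{equation}
It is linear in $\delta$ and holomorphic in families, and $s_\delta\dv v=0$ in $A$. If $h(m)\neq0$, the map $\delta\mapsto s_\delta\in A$ is injective. If moreover $v$ has no traceless zero, $h$ is an immersion at $m$.\end{prop}

\begin{proof} Since $dh(\delta)=0$, the variation $\delta u$ is multiplied by $h'_\gamma(u)$ along $\gamma$. Hence $s_\delta=\delta u/g$ is single-valued, of degree at most $n+1$. Differentiating $v(u)=0$ and using (\ref{g}) gives (\ref{unf}), and Lemma \ref{ext} applies. Reducing (\ref{unf}) modulo $(P,Q)$ gives $s_\delta\dv v=0$.

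Suppose $s_\delta\in(P,Q)$. Then $s_\delta=\omega(X)$ with $X$ affine. By (\ref{bott}), $\delta v+[v,X]$ is a constant multiple of $v$. The lines $l_0,l_1,l_2$ do not move, so the linear part of $X$ is scalar. By the normalization, $\delta$ is then a multiple $\kappa$ of the generator of the dilations. Thus $\kappa kh_{j,k}(m)=0$ for all $j,k$, and $\delta=0$ if $h(m)\neq0$. If there is no traceless zero, $\dv v$ is a unit of $A$, which gives the last assertion.\end{proof}

In one situation a finite singular point is directly visible in the holonomy. It is the confluence of two singular points into a saddle-node, studied in \cite{Gl}.

\begin{lem}\label{confl} Consider a point of $\Lambda\times M$ with $\lambda_2=0$, such that the weight one part of $w$ lies outside a certain hyperplane. In a neighborhood of this point the following holds. We have $h_{2,1}\neq0$. For $\lambda_2\neq0$, the field $v$ has a zero $q$ near the point $a_2$ of $L$, and one ratio $\rho$ of its eigenvalues extends holomorphically by $0$ to $\lambda_2=0$. In a fixed small disc, $h_{\gamma_2}$ has exactly one fixed point other than $0$, and its multiplier is $e^{-2\pi i\rho}$.\end{lem}

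\begin{proof} In the chart $z=y/x$, $r=1/x$, the field $r^{n-1}v$ reads
$$\dot z=-\Delta(1,z)+O(r),\qquad\dot r=-r\big(P_n(1,z)+rP_{n-1}(1,z)+O(r^2)\big).$$
At $(a_2,0)$ the eigenvalue along $L$ is nonzero, and the other one is $\lambda_2$ times this one. The curve $\dot z=0$ is parametrized by $r$. On it, for $\lambda_2=0$, we have $\dot r=\ell(w)r^2+\cdots$, where $\ell$ is a linear form in the weight one part. This form does not vanish on $x^{n-1}\partial_x+y^{n-1}\partial_y$.

If $\ell(w)\neq0$, we have a saddle-node of multiplicity two whose strong separatrix is $L$. Its holonomy has a double fixed point. For small $\lambda_2\neq0$ the saddle-node splits into $(a_2,0)$ and a point $q\notin L$. By the strong stable manifold theorem with parameters, the strong separatrix of $q$ is a graph over a fixed disc around $a_2$, close to $L$. It gives the second fixed point, with the stated multiplier.\end{proof}

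\section{A bound for families with constant holonomy}

In this section $\lambda$ is generic. We first show that the holonomy cannot stay constant unless the points at infinity move. We shall use the following case of the vanishing theorem of Cohen, Dimca and Orlik \cite[Theorem 1]{CDO}. Consider a rank one local system on the complement of a line arrangement in $\mathbb P^2$, and a line $\ell$ of the arrangement. Assume that the monodromy around $\ell$ is not $1$. Assume also that at each point of $\ell$ of multiplicity at least three, the product of the monodromies of the lines through this point is not $1$. Then $H^1$ of the local system vanishes.

\begin{prop}\label{finite} For fixed $\tau$, the fibers of $w\mapsto h(\tau,w)$ over nonzero values are finite.\end{prop}

\begin{proof} The fibers are algebraic. Suppose that one of them contains a curve, along which the holonomy is $(H_\gamma)$. We parametrize a branch at infinity of this curve and apply a suitable dilation $t^e$, with $e\geq1$. We obtain a holomorphic arc $w_t$, $t\in(\C,0)$, with $w_0\neq0$, such that $U=t^eu_t$ has the monodromy $(H_\gamma)$. Then $h(w_0)=0$. So $w_0=w(c)$ with $c\neq0$, and the lines $l_j+c_j=0$ are not all concurrent.

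The series $s_t=(t\partial_tu_t+eu_t)/g_t$ is single-valued, and $\nabla s_t=-t\omega_t(\partial_tv_t)$. By Lemma \ref{ext} it is a polynomial, and $s_0=-e\Delta_c$. The form
$$\Omega=t\omega_t+s_t\,dt$$
is holomorphic on $\C^2\times(\C,0)$. Near infinity it is proportional to $dU$, so it is integrable. The set $S=\{t=0,\ \Delta_c\neq0\}$ is a leaf, along which
$$\frac{dt}t=\frac1e\sum\lambda_j\frac{dl_j}{l_j+c_j}+O(t).$$
The linear part $\chi$ of the holonomy of $S$ takes the value $e^{2\pi i\lambda_j/e}$ on the meridians of the $j$-th line. We apply the vanishing theorem with $\ell=\{l_0=0\}$. This line meets $L$ in a double point, and at its other multiple points only proper partial sums of the $\lambda_j$ occur. Hence $H^1(S,\chi^k)=0$ for all $k\neq0$. These groups contain the successive obstructions to formal linearization. So the holonomy of $S$ is formally linearizable, and therefore abelian.

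Lift the loops $\gamma_j$ to $S$, at a fixed large value of $x$. On a transversal to $S$, the first integral $U$ is a nonconstant function of $t$ vanishing at $0$. It is unchanged by continuation along any commutator of these loops. So the $H_\gamma$ commute. They are then linear, since $H_{\gamma_1}(u)=\mu_1u$.\end{proof}

\begin{lem}\label{codim} Let $1\leq j\leq n$. In $\mathcal V_n$:\\
(1) the fields such that the scheme $P=Q=0$ contains a subscheme of length $j$ supported at traceless zeros have codimension at least $j$;\\
(2) if $j\geq2$, the fields such that $P=Q=\dv v=0$ contains a curvilinear subscheme of length $j$ supported at one point have codimension at least $j+1$;\\
(3) the fields having a nondegenerate zero with a holomorphic first integral of Morse type have codimension at least $n$.\end{lem}

\begin{proof} By Brian\c con's theorem \cite{Br}, the subschemes of length $i$ supported at a given point form an irreducible variety of dimension $i-1$, in which the curvilinear ones are open and dense. So the subschemes $Z$ of length $j$ with exactly $r$ curvilinear components (reduced points included) depend on at most $j+r$ parameters. For fixed $Z$, the vanishing of $P$ and $Q$ on $Z$ imposes $2j$ independent linear conditions.

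Choose linear coordinates such that $x$ separates the points of $Z$ and is a parameter on each curvilinear component. Such a component, of length $j_p$ at $p$, has the ideal $(y-\varphi(x),(x-x_p)^{j_p})$ with $\deg\varphi<j_p$. The field
$$X_p=(y-\varphi(x))\prod_{q\neq p}(x-x_q)^{j_q}\,\partial_y$$
has degree at most $j$ and vanishes on $Z$. Its divergence is nonzero at $p$ and zero at the other points $q$ of $Z$. So the traces impose at least $r$ further conditions, and this gives (1). In case (2), the fields $X_p$ and $(x-x_p)X_p$ have degree at most $j$ and divergences $1$ and $x-x_p$. We get $2j+2$ conditions against $j+1$ parameters.

For (3), the trace gives one condition. It remains to show that the nonlinear terms for which $x\partial_x-y\partial_y+\cdots$ has a formal first integral $G=xy+\cdots$ have codimension at least $n-1$. They form a closed algebraic set, which the homotheties of the plane contract to $0$. So it suffices to find a linear subspace of dimension $n-1$ meeting this set only at $0$. Take
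$$v=x\big(1+\alpha(x)+\alpha(y)\big)\partial_x-y\partial_y,\qquad\alpha(x)=\sum_{k=1}^{n-1}\alpha_kx^k,$$
and let $\alpha_i$ be the first nonzero coefficient. If $G$ exists, $G/xy$ is a unit, and the series $\psi=\log(G/xy)+\sum\alpha_k(x^k-y^k)/k$ satisfies
$$v(\psi)=\alpha(x)\big(\alpha(x)+\alpha(y)\big)=\alpha_i^2(x^{2i}+x^iy^i)+\cdots.$$
Subtracting a series in $G$, we may assume that $\psi$ has order at least $2i$. This is a contradiction, because $x^iy^i$ does not occur in the image of $x\partial_x-y\partial_y$.\end{proof}

By (1), the fields with a traceless zero form a proper subset of $M$. It is the \textit{traceless hypersurface}, defined by the determinant of $\dv v$ on $A$. At its general point there is only one traceless zero, and it is nondegenerate. By Proposition \ref{inf}, $h$ is an immersion at a general point of $M$.

\begin{thm}\label{iso} Let $Y\subset M$ be a connected locally closed submanifold on which $h$ is nowhere zero and has constant rank, with fibers of dimension $f\geq1$. Then $f\leq n-2$ and $\operatorname{codim}Y\geq f+2$.\end{thm}

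\begin{proof} The first inequality follows from Proposition \ref{finite}, since $\dim T=n-2$. We shrink $Y$ so that the zeros of $v$ are holomorphic functions on $Y$ with constant Milnor numbers, and so that each trace vanishes everywhere or nowhere. Below, $\delta$ is a vector tangent to a fiber of $h|_Y$. The polynomials $s_\delta$ span a subspace of dimension $f$ in $A=\bigoplus_pA_p$. They have no component at the zeros with nonzero trace.

Suppose first that some $s_\delta$ does not vanish at a nondegenerate zero $p$. This remains true on an open subset of $Y$. Take an arc $v_t$ in the fiber, tangent to $\delta$. Equation (\ref{unf}) says exactly that $\omega_t+s_t\,dt$ is integrable, and this form does not vanish at $(p,0)$. By the Frobenius theorem, $v$ has a Morse first integral at $p$. Lemma \ref{codim} (3) gives $\operatorname{codim}Y\geq n\geq f+2$.

Otherwise, all the $s_\delta$ lie in the sum $A'$ of the $A_p$ over the degenerate traceless zeros. Let $\nu=\dim A'$. The residue pairing is nondegenerate on $A'$. By the Euler--Jacobi formula, the total residue vanishes on polynomials of degree at most $2n-3$ \cite[Chapter 5]{GH}. So the $s_\delta$ are orthogonal to the polynomials of degree at most $n-4$. These span a subspace of $A'$ of dimension at least $\min(\nu,n-3)$. Hence $\nu\geq f+n-3$. If $\nu\geq f+2$, Lemma \ref{codim} (1) with $j=f+2$ ends the proof.

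In the remaining case $n\leq4$ and $\nu=f+1\in\{2,3\}$. There is a single degenerate traceless zero $p$. Its linear part has rank one, so $A_p$ is curvilinear. If some $s_\delta(p)$ is nonzero, then $\dv v=0$ in $A_p$ on an open subset of $Y$, and Lemma \ref{codim} (2) gives $\operatorname{codim}Y\geq\nu+1=f+2$.

Suppose finally that $s_\delta(p)=0$ for all $\delta$. Let $X$ be the constant field equal to the velocity of $p$ along $\delta$, and $s=s_\delta+\omega(X)$. By (\ref{bott}) and (\ref{unf}), $\nabla s=-\omega(\delta v+[X,v])$, and $\delta v+[X,v]$ vanishes at $p$. So $\nabla s$ vanishes to order two at $p$. So does $s\dv v$, and therefore so does $v(s)$. Thus $ds(p)$ vanishes on the image of $Dv(p)$. This image is also the kernel of $Dv(p)$, which is the tangent space of the scheme $P=Q=0$. Hence $s_\delta$ lies in the square of the maximal ideal of $A_p$. This gives $f\leq\nu-2$, a contradiction.\end{proof}

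\section{A criterion from periods}

Let $\mathcal R$ be the countable ring of holomorphic functions on $\Lambda\times T$ generated over $\Q$ by the $\lambda_j$, the $a_j$, the $\mu_j^{\pm1}$ and the coefficients of the polynomials $h_{j,k}$. We call $(\lambda,\tau)$ \textit{generic} if $\lambda$ is generic and no nonzero element of $\mathcal R$ vanishes at $(\lambda,\tau)$. In particular:\\
-- no M\"obius map sends the points $l_j=0$ of $L$ to the numbers $\lambda_j$;\\
-- the Jacobian determinant of $v_n$ has simple factors and is prime to $\dv v_n$.\\
For the second property, recall that a general rational map has simple critical points, and compose $v_n$ with a general linear map.

\begin{thm}\label{graded} Let $(\lambda,\tau)$ be generic, $\lambda'-\lambda\in\Z^{n+1}$ and $\tau'\in T$. Let $\Phi$ be a graded polynomial automorphism of $W$ such that $h(\lambda',\tau',\Phi(w))=h(\lambda,\tau,w)$ for all $w$. Then $\lambda'=\lambda$, $a'=a$, and $\Phi$ is a dilation.\end{thm}

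The constant fields $b\in\C^2$ have the highest weight, so
$$\Phi(w+b)=\Phi(w)+Bb,\qquad B\in GL_2(\C).$$
Let $D$ be the quotient of $\C^{n+1}$ by the vectors $(l_j(b))_j$, $b\in\C^2$. It is the space of the parameters $c$ modulo translations. By Proposition \ref{linear} and the remark following it, $\Phi(w(c))=w'(c')$, where $c\mapsto c'$ is a linear isomorphism $D\to D'$.

We first compute the variation of the holonomy at $w(c)$ in the direction $b$. This plays the part of the period formula of \cite[Section 4]{P}; see \cite{Mo} for such integrals near logarithmic foliations.

At $w(c)$ we have $u=1/F$, with $F=\prod(l_j+c_j)^{\lambda_j}$. The variation of $u$ satisfies $v(\delta u/u)=b(\log F)$. If $\theta$ is the time form of $v$, then $dx\wedge dy=\Delta_c\,\frac{du}u\wedge\theta$. For $\gamma\in[\pi,\pi]$, the variation of $h_\gamma(u)$ is the product of $u$ and of the integral of $b(\log F)\theta$ along the lift of $\gamma$ to the level $u$. By Cauchy's formula, its coefficient of $u^{k+1}$ is
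$$\frac1{2\pi i}\iint F^k\,b(\log F)\,\frac{dx\wedge dy}{\Delta_c},$$
where the integral is over the torus swept out by these lifts along a small circle $|u|=\mathrm{const}$. Put $\eta_j=\partial/\partial c_j$. This coefficient is then $K_bI_k$, with
\begin{equation}\label{period}I_k(c)=\frac1{2\pi i}\iint F^k\,\frac{dx\wedge dy}{\Delta_c},\qquad K_b=\sum_{j=0}^n\frac{\lambda_jl_j(b)}{k\lambda_j-1}\,\eta_j.\end{equation}

We expand $I_k$ in $c$ and take the residue at $x=\infty$. This shows that $I_k$ is a homogeneous polynomial of degree $k-n+1$ on $D$. For $|e|=k-n+1$, the constant $\eta_0^{e_0}\cdots\eta_n^{e_n}I_k$ is a nonzero multiple of
\begin{equation}\label{lauricella}\int_\gamma\prod_{j=1}^n(z-a_j)^{k\lambda_j-1-e_j}\,dz.\end{equation}
So $I_k$ depends only on the class of $\gamma$ in the twisted homology of $L^*$ for these integrands. The classes of commutators span this homology, and we extend $I_k$ to it by linearity.

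We regard the $\eta_j$ as linear forms on $D^*=\{\alpha:\sum\alpha_jl_j=0\}$. Their linear relations are the $\sum l_j(b)\eta_j=0$. Each nontrivial relation has at least three terms, so no two $\eta_j$ are proportional. Put
$$\eta=\eta_0\cdots\eta_n,\qquad\Psi=\sum\lambda_j\log\eta_j,\qquad c_\alpha=\sum\alpha_jc_j\quad(\alpha\in D^*).$$
Since $c_\alpha=\sum\alpha_j(l_j+c_j)$, we have $c_\alpha\eta I_k=\sum\alpha_j(k\lambda_j-1)(\eta/\eta_j)I_k$. For a polynomial $S$ in the $\eta_j$, we have $c_\alpha S=Sc_\alpha-\partial_\alpha S$ as operators. Hence
\begin{equation}\label{weyl}c_\alpha S\,I_k=(kS\,\partial_\alpha\Psi-\partial_\alpha S)\,I_k\qquad\text{if $\eta$ divides }S.\end{equation}
This expresses the classical Fourier duality for hypergeometric integrals of arrangements. We allow the coefficients of $S$ to be rational functions of $k$, and identities such as (\ref{weyl}) are then understood for large integers $k$.

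\begin{lem}\label{free} For each $k$ in an infinite set, choose a nonzero twisted cycle, and let $I_k$ be the corresponding polynomial. No nonzero $S\in\C(k)[D^*]$ annihilates $I_k$ for all large $k$ in this set.\end{lem}

\begin{proof} Such $S$ form an ideal. By (\ref{weyl}) applied to $\eta S$, this ideal is stable under the derivations $\eta\partial_\alpha$. If it is nonzero, differentiating a nonzero element down to a constant shows that it contains a power $\eta^r$.

For large $k$, choose $e^0$ with all $e^0_j\geq r$ and $|e^0|=k-n$. Let $e$ be obtained by adding $1$ to one of $e^0_1,\dots,e^0_n$. The integrands (\ref{lauricella}) are then the products of a fixed multivalued function with the forms $dz/(z-a_j)$. No exponent of this function is an integer, at the $a_j$ or at infinity, so these forms span the twisted cohomology \cite[Chapter 2]{AK}. One of the periods is therefore nonzero, and $\eta^rI_k\neq0$.\end{proof}

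\begin{prop}\label{first} Under the hypotheses of Theorem \ref{graded}, $\lambda'=\lambda$ and $a'=a$. The maps $c\mapsto c'$ and $B$ are scalar.\end{prop}

\begin{proof} We transport the primed objects to $D$ by $c\mapsto c'$. Fix $b\neq0$, and put $K=K_b$, $K'=K'_{Bb}$.

We first check that $b\mapsto K_b$ is injective on $\C(k)^2$. Suppose $K_b=0$ with $b\neq0$. Then $\lambda_jl_j(b)/(k\lambda_j-1)=l_j(\tilde b)$ for some $\tilde b$ and all $j$. The vectors $b$ and $\tilde b$ are independent, because the $\lambda_j$ are distinct. So the $\lambda_j$ are the images of the points $l_j=0$ under a M\"obius map, which is excluded.

Differentiating the hypothesis on $\Phi$ gives $KI_k=K'I_k'$ for every twisted cycle. In particular $K'\neq0$, by Lemma \ref{free}. We apply $c_\alpha\eta\eta'$ to both sides and use (\ref{weyl}). We then apply $K'$, and replace $K'I'_k$ by $KI_k$. We find that the polynomial
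$$\eta\eta'KK'\big(k\,\partial_\alpha(\Psi-\Psi')-\partial_\alpha\log(K/K')\big)$$
annihilates $I_k$. By Lemma \ref{free}, $k\,d(\Psi-\Psi')=d\log(K/K')$ on $D^*$, where $k$ is now an indeterminate. The right side has integer residues, and the left side has residues in $k\C$. So both sides vanish.

The equality $\sum\lambda_j\,d\log\eta_j=\sum\lambda'_j\,d\log\eta'_j$ shows that the $\eta'_j$ are proportional to the $\eta_j$ up to a permutation, with the same indices. The permutation is trivial, because the $\lambda_j$ are distinct modulo $\Z$. Thus $\lambda'=\lambda$ and $\eta'_j=t_j\eta_j$. Comparing linear relations, we get $t_jl'_j=l_j\circ G$ for some $G\in GL_2(\C)$. The map $G$ preserves the three normalized lines, so it is scalar. Hence $a'=a$, all the $t_j$ are equal, and $c\mapsto c'$ is scalar. Finally $K/K'\in\C(k)$, so $Bb$ is proportional to $b$ for every $b$.\end{proof}

The markings $\tau$ and $\tau'$ may still differ by a braid, and the first order computation cannot exclude this. Lemma \ref{confl} will be used to finish the proof.

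\begin{proof}[Proof of Theorem \ref{graded}] \textit{First step: reduction to a unipotent map.} The two markings differ by an automorphism $\beta$ of $\pi$ which sends each $\gamma_j$ to a conjugate. We may assume $\beta\gamma_1=\gamma_1$. A change of the determination of $u_1$ is absorbed by a dilation. So, after composing $\Phi$ with a dilation, the hypothesis becomes
$$h_\gamma(\Phi(w))=h_{\beta\gamma}(w),$$
where everything is now computed at $(\lambda,\tau)$. Write $c'=tc$ and $B=B_0\operatorname{Id}$. The polynomial $K_bI_k$ has degree $k-n$, so it vanishes for the cycle $\beta\gamma-B_0t^{k-n}\gamma$. By Lemma \ref{free}, $\beta$ acts on the twisted homology by the scalar $B_0t^{k-n}$ for all large $k$.

Let $H_{j,k}$ be indeterminates standing for the $h_{j,k}$. Substitution of the words $\beta\gamma_j$ defines a graded automorphism of $\Z[\mu^{\pm1}][H_{j,k}]$. Its linear part in weight $k$ is the action of $\beta$ on twisted cohomology, written on the cocycles which vanish on $\gamma_1$. This is $\Gamma(\mu_1^k,\dots,\mu_n^k)$, where $\Gamma$ is an invertible matrix over $\Z[\mu^{\pm1}]$ with $\Gamma(1,\dots,1)=\operatorname{Id}$ (the Gassner matrix of $\beta$). The $\mu_j$ are algebraically independent, so $\Gamma$ is a scalar matrix. This scalar is a unit equal to $1$ at $(1,\dots,1)$, hence a monomial $\Gamma_0$. From $B_0t^{k-n}=\Gamma_0^k$ for large $k$, we get $t=\Gamma_0$ and $B_0=\Gamma_0^n$.

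We compose both $\Phi$ and the substitution with the dilation $\Gamma_0^{-1}$. We obtain
$$\Phi(w+b)=\Phi(w)+b,\qquad h\circ\Phi=\tilde\beta\circ h,$$
where $\tilde\beta$ is graded, is defined over $\Z[\mu^{\pm1}]$, and has the identity as linear part. So $\tilde\beta^*$ is unipotent in each weight. It changes the series $H_{\gamma_2}$ by a formal conjugacy. We must prove that $\Phi=\operatorname{Id}$.

For a general constant field $b$, the field $v_n+b$ has no traceless zero and is not logarithmic. So $h$ is an immersion at the point $b\in W$, which $\Phi$ fixes. Since $\Phi^*$ is unipotent on the $h_{j,k}$, it is unipotent on the jets of every order at $b$. It is therefore unipotent on the polynomials of each weight. The derivations $\zeta=\log\Phi^*$ and $Z=\log\tilde\beta^*$ have weight zero, and
\begin{equation}\label{zeta}\zeta(h_{j,k})=Z(H_{j,k})\circ h.\end{equation}

\textit{Second step: $\zeta$ preserves the Baum--Bott indices.} We view (\ref{zeta}) as a linear system for the finitely many coefficients of $\zeta$. Its coefficients lie in $\mathcal R$, and it has a unique solution at our generic point. So it has a unique solution over the fraction field of $\mathcal R$. After clearing a denominator $d\in\mathcal R$, we get a vector field $\tilde\zeta$ on $W$ which is holomorphic in $(\lambda,\tau)$ on the whole of $\Lambda\times T$. It satisfies (\ref{zeta}) with $dZ$ in place of $Z$.

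Put $\varepsilon=\mu_2-1$, and consider the ring
$$\mathcal S=\Q[\mu_j^{\pm1}\ (j\neq2),\ H_{j,k},\ H_{2,1}^{-1}][[\varepsilon]].$$
The series $H_{\gamma_2}(u)=(1+\varepsilon)u(1+H_{2,1}u+\cdots)$ has a unique nonzero fixed point in $\varepsilon\mathcal S$. Let $\Theta\in\mathcal S$ be its multiplier. The map $\tilde\beta^*$ fixes $H_{2,1}$, so it acts on $\mathcal S$. It fixes $\Theta$, since a multiplier is invariant under conjugacy. Reducing modulo the powers of $\varepsilon$, we get $Z\Theta=0$.

In the neighborhood given by Lemma \ref{confl}, $\Theta\circ h$ is the expansion in $\varepsilon$ of $e^{-2\pi i\rho}$. Hence $\tilde\zeta$ annihilates $\rho$, and so it annihilates the Baum--Bott index of the zero $q$. Now the set of $(\lambda,\tau,w,q)$ with $v(q)=0$ is a connected manifold, as one sees by solving for the constant term. By analytic continuation, $\tilde\zeta$ annihilates the index of every nondegenerate zero. So does $\zeta$ at our generic point.

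\textit{Third step: $\zeta=0$.} Fix $w$, and let $\delta v=\zeta(w)\in W$. We have $\zeta(w+b)=\delta v$ for all $b$. Every point of $\C^2$ is a zero of some $v+b$, and this zero moves with velocity $-X$, where $X=(Dv)^{-1}\delta v$. The second step gives the identity of rational functions
$$\delta\big((\dv v)^2/J\big)=X\big((\dv v)^2/J\big).$$
The polynomial $J$ is reduced and prime to $\dv v$, and the left side has at most a double pole along $J=0$. Along a component of this curve, the polynomial field $JX$ lies in $\ker Dv$. This kernel is generically transverse to the curve, because $v:\C^2\to\C^2$ is a finite map. If $JX$ did not vanish on the component, the right side would have a triple pole. So $X$ is a polynomial field.

Since $Dv\cdot X=\delta v$ has degree at most $n-1$ and $\det Dv_n\neq0$, the field $X$ is constant. Then $\delta v$ is an infinitesimal translation which lies in $W$, so it is zero.\end{proof}

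\section{The holonomy as a complete invariant}

Fix a generic $\lambda$ and $\lambda'\in\Lambda$ with $\lambda'-\lambda\in\Z^{n+1}$. We write $h'$ for $h(\lambda',\cdot)$. The set
$$R=\{(m,m')\in M\times M:\ h(m)=h'(m')\}$$
is closed and analytic. Each of its irreducible components is invariant under simultaneous dilations. Let $X$ be the normalization of a component, with projections $\pr,\pr':X\to M$. We call $X$ \textit{dominant} if $\pr$ has generic rank $N$. Since $h$ and $h'$ are generically immersions, $\pr'$ then has generic rank $N$ too, and $\dim X=N$.

\begin{prop}\label{poly} Let $X$ be dominant. Assume one of the following conditions:\\
(a) $h$ and $h'$ are generically injective in a neighborhood of a general point of their traceless hypersurfaces;\\
(b) on a nonempty open subset of $X$, the fields $v$ and $v'$ have the same Baum--Bott indices at their zeros.\\
Then, near any point where $\pr$ and $\pr'$ are local biholomorphisms,
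$$\pr'\circ\pr^{-1}(\tau,w)=(\tau'(\tau),\Phi_\tau(w)),$$
where $\Phi_\tau$ is a graded polynomial automorphism of $W$ and $h'(\tau',\Phi_\tau(\cdot))=h(\tau,\cdot)$.\end{prop}

\begin{proof} We first show that $\pr$ is unramified on the smooth part of $X$. If not, its Jacobian vanishes along a hypersurface $E$. Let $e$ be a general point of $E$. Near $e$, the images $Y=\pr(E)$ and $Y'=\pr'(E)$ are submanifolds, and $E\to Y\times Y'$ is an immersion. We have $h(\pr(e))\neq0$, since otherwise $\dim E\leq2(2n-3)<N-1$.

The maps $h|_Y$ and $h'|_{Y'}$ have the same rank $r$. Let $f$ and $f'$ be the dimensions of their fibers. Then $N-1=\dim E\leq r+f+f'$. If $\max(f,f')\geq1$, Theorem \ref{iso} gives $r+2\max(f,f')\leq N-2$, which is impossible. So $f=f'=0$, and $E$ maps isomorphically onto the hypersurfaces $Y$ and $Y'$ near $e$. In particular $\pr$ is finite near $e$.

It now suffices to show that $\pr(\xi)$ determines $\pr'(\xi)$ for general $\xi$ near $e$. Indeed $\pr$ is then generically injective near $e$, hence unramified at $e$, a contradiction. If $Y'$ is not contained in the traceless hypersurface, the claim follows from Proposition \ref{inf}. Otherwise $\pr'(e)$ is a general point of this hypersurface, and the claim is clear under (a).

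Under (b), consider the binary form
$$\det{}_A\big(S_1J-S_2(\dv v)^2\big)=\prod_p\big(S_1J(p)-S_2(\dv v)(p)^2\big)^{\dim A_p}.$$
The forms of $v$ and $v'$ are proportional on all of $X$. Neither vanishes at $e$, by Lemma \ref{codim} (1) with $j=2$. So $v$, like $v'$, has exactly one traceless zero at $e$, and it is nondegenerate. Let $\sigma$ and $\sigma'$ be the values of $\dv/\sqrt J$ at the continuations of these two zeros. Near $e$ we have $\sigma'=\pm\sigma$, with a fixed sign. The function $\sigma'$ vanishes on $Y'$, and $d\sigma'\neq0$, as one sees by varying the linear part at the zero. As $h'|_{Y'}$ is an immersion, so is $(h',\sigma')$. This proves the claim.

\medskip
Let $w_i$ be a coordinate of weight $k_i$ on $W$. The field $\partial/\partial w_i$ lifts by $\pr$ to the smooth part of $X$. Since $X$ is normal, the lift is a derivation of the holomorphic functions on $X$, and it lowers weights by $k_i$. A holomorphic function of negative weight on $X$ is zero. Indeed, the images of a point under the dilations $t$ with $0<|t|\leq1$ stay in a compact subset of $X$, because $X\to M\times M$ is proper.

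The functions $a'_j$ have weight zero, so they do not depend on $w$. Each coordinate of $w'$ is annihilated by sufficiently many derivations, so it is a polynomial in $w$, of the same weight. By symmetry, the inverse map is also polynomial. The relation between $h$ and $h'$ extends to all of $W$ by analytic continuation.\end{proof}

\begin{lem}\label{cusp} Condition (a) holds for generic $\lambda$.\end{lem}

\begin{proof} We let $\lambda$ vary in the part of $\Lambda$ where no index vanishes. The traceless hypersurfaces form a hypersurface $\mathcal T$ of $\Lambda\times M$. For given points $p\neq q$, the conditions $v(p)=v(q)=0$ and $(\dv v)(p)=0$ are independent conditions on the affine part of $v$. Hence $\mathcal T$ is irreducible, and so is the variety of these triples $(v,p,q)$.

By Theorem \ref{iso}, the restriction of $(\lambda,h)$ to $\mathcal T$ is generically an immersion. So, outside a proper analytic subset of $\mathcal T$, there are local coordinates $(\xi,t)$ with the following properties: $\mathcal T=\{t=0\}$, the $\xi_i$ are components of $(\lambda,h)$, and one further component has the form $\varphi(\xi)+t^e$. Let $d$ be the greatest common divisor of the exponents of $t$ occurring in all the components. It is the order of the group of germs which fix $\mathcal T$ pointwise and preserve $(\lambda,h)$, so it is constant on this connected open part of $\mathcal T$. If $d=1$, the map $(\lambda,h)$ is generically injective near a general point of $\mathcal T$. This remains true for generic fixed $\lambda$, and we are done.

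Suppose $d\geq2$. The germs $\iota(\xi,t)=(\xi,e^{2\pi i/d}t)$ glue along this open part of $\mathcal T$. We may center the neighborhood of Lemma \ref{confl} at a field with a traceless zero, since the affine part of $v$ is free. This neighborhood then meets $\mathcal T$. In it, the Baum--Bott index of $q$ is determined by $(\lambda,h)$, so it is invariant under $\iota$. By irreducibility, the same holds for the index of every zero other than the traceless one. The sum of all the indices depends only on $\lambda$, by the Baum--Bott formula \cite{BB}. So the last index is invariant as well.

Now fix a generic $\lambda$. The graph of $\iota$ lies in a dominant component of $R$, with $\lambda'=\lambda$, which satisfies (b). By Proposition \ref{poly} and Theorem \ref{graded}, for almost every $\tau$ we have $\iota(\tau,w)=(\tau',\Phi_\tau(w))$, where $\Phi_\tau$ is a dilation. As $\iota$ fixes a piece of hypersurface in $\{\tau\}\times W$ pointwise, $\tau'=\tau$ and $\Phi_\tau=\operatorname{Id}$. Hence $\iota=\operatorname{Id}$, a contradiction.\end{proof}

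\begin{thm}\label{main} Outside a meager subset of measure zero in $\mathcal A_n$, a vector field is affinely equivalent to every element of $\mathcal A_n$ with the same holonomy.\end{thm}

\begin{proof} Call $(\lambda,m)$ \textit{bad} if (\ref{same}) has a solution $(\lambda',m')$ which does not satisfy all three of the following conditions: $\lambda'=\lambda$, $a'=a$, and $w'$ is a dilate of $w$. These conditions are constructible, so the bad set is a countable union of compact sets.

Fix a generic $\lambda$ such that $(\lambda,\tau)$ is generic for almost every $\tau$. There are countably many $\lambda'$, and for each of them countably many components of $R$. A component which is not dominant projects onto a null subset of $M$. In a dominant component, the points where $\pr$ or $\pr'$ is not a local biholomorphism also project onto a null set. At any other point with $(\lambda,\tau)$ generic, Lemma \ref{cusp}, Proposition \ref{poly} and Theorem \ref{graded} show that the three conditions hold. So the bad points form a null subset of $M$.

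By Fubini's theorem the bad set has measure zero. It is a countable union of compact null sets, so it is also meager. The nongeneric $\lambda$ may be absorbed in a set of the same kind: to derive (\ref{same}) we only need that $\lambda$ has no real coordinate. Finally, normalization is locally a holomorphic submersion from $\mathcal A_n$ to $\Lambda\times M$, so these properties pass to $\mathcal A_n$.\end{proof}

\section{Open problems}

Concerning the class $\mathcal A_n$, the following questions remain:
\begin{itemize}
\item Does Theorem 1 hold on an open dense set? Our exceptional set involves infinitely many markings and is not explicit.
\item How many Taylor coefficients of the holonomy are needed to recover the vector field?
\item Is it enough that the two holonomy groups be conjugate as subgroups of the group of formal diffeomorphisms? We used the homeomorphism to preserve the conjugacy class of $\gamma_2$ in Section 3.
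\end{itemize}
One may also ask for similar statements in other settings:
\begin{itemize}
\item for foliations which preserve a given smooth plane curve of higher degree, where the dilations are no longer available;
\item for polynomial vector fields on $\C^m$, $m\geq3$, with a suitable replacement for the holonomy of the line at infinity.
\end{itemize}

\end{document}
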